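\documentclass[journal,10pt,onecolumn]{IEEEtran}
\usepackage{amsfonts,amsmath,amsthm,cite}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{exa*}{Example}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\begin{document}
\title{A Rankin Bound for Convex Bodies: Polytope Approximation Within Any Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\eps\in(0,1)$, every convex body in $\bbR^d$ is shown to lie within Banach--Mazur distance $1/(1-\eps)$ of a polytope with $O(d^6)\,\eps^{-(d-1)/2}$ vertices, and of another with that many facets. The prefactor was previously exponential in $d$. For approximation within a factor of two, the count drops from $2^d$ to $2^{d/2}$, up to polynomial factors. The proof rests on an extension of Rankin's bound on spherical codes to nonnegative matrices with few negative eigenvalues, which is sharp up to a factor linear in their number.
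\end{abstract}

\section{Introduction}

\IEEEPARstart{W}{hen} a convex body is replaced by a polytope, one would like to use few vertices without distorting the body much. Given a convex body $K\subset\bbR^d$ and $\eps\in(0,1)$, let $V(K,\eps)$ be the least number of vertices of a polytope $P$ such that, for some $z\in\bbR^d$,
\begin{align}
(1-\eps)K+\eps z\subset P\subset K. \label{eq:approx}
\end{align}
Thus $K$ and $P$ are within Banach--Mazur distance $1/(1-\eps)$. The worst-case cost of this accuracy is
\begin{align}
V_d(\eps)=\sup_{K\subset\bbR^d}V(K,\eps).
\end{align}

In a fixed dimension, the behavior of $V_d(\eps)$ is classical. The constructions of Dudley \cite{Dudley} and of Bronshtein and Ivanov \cite{BI} give
\begin{align}
V_d(\eps)\le d^{O(d)}\,\eps^{-\frac{d-1}{2}}, \label{eq:DBI}
\end{align}
and the Euclidean ball shows that the power of $\eps$ is optimal. In high dimension, however, the prefactor in \eqref{eq:DBI} dominates, and the dependence of such estimates on $d$ remains a central question in the area (see, e.g., \cite[Problem 8.1]{Hoehner}). For symmetric bodies and small $\eps$, Barvinok \cite{Barvinok} obtains $(O(\eps^{-1/2}\log\frac1\eps))^d$ vertices. Nasz\'odi, Nazarov and Ryabogin \cite{NNR} remove both the symmetry assumption and the logarithm, showing that
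\begin{align}
V_d(\eps)\le \rme^{O(d)}\,\eps^{-\frac{d-1}{2}},\qquad \eps<\tfrac12 . \label{eq:NNR}
\end{align}
Another proof of \eqref{eq:NNR} is given by Arya, da Fonseca and Mount \cite{AFM}.

When $\eps$ is a constant, the unspecified factor in \eqref{eq:NNR} is as large as the quantity being estimated. In that regime, the best explicit exponent known to us for general bodies is due to Nasz\'odi \cite{Naszodi}:
\begin{align}
V_d(\eps)\le O\big(d^2\log\tfrac{\rme}{\eps}\big)\,\eps^{-d}. \label{eq:Naszodi}
\end{align}
It has no exponential prefactor, but its power of $\eps$ is twice that in \eqref{eq:NNR}. For symmetric bodies and $\eps$ close to $1$, much smaller bounds are available \cite{Barvinok}, and they can also be derived from rank bounds for perturbed triangular matrices \cite{Triangular}. Huang and Rudelson \cite{HR} show that these bounds fail without symmetry when $z$ is the barycenter. This leaves open whether a single estimate can have both the power of $\eps$ in \eqref{eq:NNR} and a polynomial prefactor as in \eqref{eq:Naszodi}.

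Such an estimate is known for the related problem of spherical codes. Rankin \cite{Rankin} shows that $n$ unit vectors in $\bbR^d$ with pairwise inner products at most $1-\eps$ satisfy
\begin{align}
n\le d^{O(1)}\,\eps^{-\frac{d-1}{2}}. \label{eq:Rankin}
\end{align}
His proof is Euclidean, whereas the pairing between the boundary points of a general body and its supporting hyperplanes is neither symmetric nor positive definite. We show that neither property is needed: it suffices to control the number of eigenvalues of one sign. As a result, we answer the question above by proving that, for all $d\ge2$ and $\eps\in(0,1)$,
\begin{align}
V_d(\eps)\le O(d^6)\,\eps^{-\frac{d-1}{2}}. \label{eq:intro}
\end{align}
For $\eps=\frac12$, the exponential growth in \eqref{eq:intro} is $2^{d/2}\approx1.41^d$. In comparison, \eqref{eq:Naszodi} gives $2^d$, and \cite[Theorem 1.1]{Barvinok} gives about $1.77^d$ for symmetric bodies.

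Section~\ref{sec:notation} collects the notation. Section~\ref{sec:results} presents the results, discusses their sharpness and outlines the arguments, which are carried out in Section~\ref{sec:proofs}. Five auxiliary lemmas are deferred to the Appendices.

\section{Notation and Definitions}\label{sec:notation}

Logarithms are natural. A \emph{convex body} is a compact convex set with nonempty interior. Its support function and its polar are
\begin{align}
h_K(u)=\max_{x\in K}\ip{x}{u},\qquad K^\circ=\{y\colon \ip{x}{y}\le1\ \ \forall x\in K\}.
\end{align}
The counterpart of $V(K,\eps)$ for facets, denoted by $F(K,\eps)$, is the least number of closed half-spaces whose intersection contains $K$ and is contained in a translate of $(1-\eps)^{-1}K$.

For probability vectors $\mu,\nu\in\bbR^n$, the relative entropy is $D(\mu\|\nu)=\sum_i\mu_i\log(\mu_i/\nu_i)$, and $\Var_\mu$ is the variance under $\mu$. Inequalities between vectors are coordinatewise. In particular, $\mu\le M\nu$ says that the R\'enyi divergence of infinite order between $\mu$ and $\nu$ is at most $\log M$. For a symmetric $n\times n$ matrix $S$, we write
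\begin{align}
S(g)=\sum_{i,j}S_{ij}g_ig_j,\qquad \cH=\Big\{g\in\bbR^n\colon\sum_ig_i=0\Big\}.
\end{align}
Given an integer $r\ge1$, let $\cS_r$ be the class of symmetric matrices, of any size, that have nonnegative entries and zero diagonal, and whose quadratic form has at most $r$ negative eigenvalues on $\cH$. This class is closed under taking principal submatrices. The eigenvalue condition holds whenever
\begin{align}
S(g)=-\Big\langle\sum_ig_iX_i,\sum_jg_jY_j\Big\rangle\qquad\forall g\in\cH \label{eq:index}
\end{align}
for some vectors $X_i,Y_j$ such that the $Y_j$ lie in an affine subspace of dimension $r$. Indeed, the form then vanishes on a subspace of $\cH$ of codimension at most $r$.

With $\varphi$ and $\Phi$ denoting the standard normal density and distribution function, the \emph{Gaussian isoperimetric function} is
\begin{align}
I(t)=\varphi(\Phi^{-1}(t)),\qquad I(0)=I(1)=0.
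\end{align}
It is continuous on $[0,1]$, symmetric about $\frac12$, and bounded by $(2\pi)^{-1/2}<\frac25$. On $(0,1)$ it satisfies
\begin{align}
I'=-\Phi^{-1},\qquad I''=-1/I. \label{eq:ODE}
\end{align}
By strict concavity, the function $\rho(t)=I(t)/t$ decreases strictly from $\infty$ to $0$ on $(0,1]$.

\section{Statement of the Results}\label{sec:results}

A matrix $S\in\cS_r$ may be viewed as a dissimilarity between $n$ objects, and $S(\nu)$ as the mean dissimilarity of two independent draws from $\nu$. Theorem~\ref{thm:rankin} quantifies how much this mean can be lowered by keeping only a fraction $1/M$ of the mass. Theorem~\ref{thm:main} turns that inequality into \eqref{eq:intro}.

\begin{thm}[Generalized Rankin Bound]\label{thm:rankin}
For every $S\in\cS_r$, every probability vector $\nu$ and every $M\ge1$, there is a probability vector $\mu\le M\nu$ such that
\begin{align}
S(\mu)\le\Big(\frac{70\,r}{M}\Big)^{\frac2r}S(\nu). \label{eq:thm1}
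\end{align}
\end{thm}

The proof has two stages. The first constrains the average of $\log(\mu_i/\nu_i)$, and the second constrains its maximum. In each stage, the second-order condition at a minimizer bounds the largest eigenvalue of a quadratic form whose trace is a mean dissimilarity. Comparisons of this kind between the spectrum and the trace underlie the density decrement arguments for low-rank matrices of Sudakov and Tomon \cite{ST}, and trading relative entropy for covariance is the principle behind Eldan's measure decompositions \cite{Eldan}. The second stage uses \eqref{eq:ODE}, the identity behind Bobkov's inequality \cite{Bobkov}.

The name of Theorem~\ref{thm:rankin} is explained by the following consequence.

\begin{cor}[Perturbed Identity Matrices]\label{cor:matrix}
Let $\eps\in(0,1]$, and let $A$ be a real $n\times n$ matrix of rank $r$ with $A_{ii}=1$ for all $i$. Suppose that either $|A_{ij}|\le1-\eps$ for all $i\ne j$, or $A_{ij}\le1-\eps$ for all $i\neq j$ and $\sum_{i,j}A_{ij}\ge0$. Then
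\begin{align}
n\le120\,r(r+1)\,\eps^{-\frac r2}.
\end{align}
\end{cor}

For a Gram matrix and constant $\eps$, Corollary~\ref{cor:matrix} is \eqref{eq:Rankin} up to a polynomial factor. In general, $A$ need not be symmetric. The corollary complements Alon's bound \cite{Alon}, which is stronger when the off-diagonal entries are small in absolute value.

\begin{thm}[Polytope Approximation at Every Accuracy]\label{thm:main}
For every $d\ge2$, every convex body $K\subset\bbR^d$ and every $\eps\in(0,1)$,
\begin{align}
\max\{V(K,\eps),F(K,\eps)\}\le C\,d^6\,\eps^{-\frac{d-1}{2}}, \label{eq:thm2}
\end{align}
where $C=2\cdot10^6$.
\end{thm}

As in \cite{NNR} and \cite{Naszodi}, we draw the vertices at random from a measure that gives large mass to every cap of $K$. In those works the measure is built from volume. Here it comes from a minimax argument, in which the measure plays against a prior on the caps, as a universal code plays against a prior on the sources in the redundancy-capacity theorem \cite{Gallager}. Theorem~\ref{thm:rankin} provides a good response to each prior, as long as $z$ is suitably centered for that prior. A fixed point then selects the measure and the center together.

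\begin{cor}[Symmetric Bodies]\label{cor:sym}
If $K=-K$, then \eqref{eq:approx} holds with $z=0$ for a symmetric polytope with at most $2Cd^6\eps^{-(d-1)/2}$ vertices. Moreover, for every $\tau>1$, every real normed space of dimension $d\ge2$ embeds linearly in $\ell_\infty^N$ with distortion at most $\tau$, for some
\begin{align}
N\le C\,d^6\Big(\frac{\tau}{\tau-1}\Big)^{\frac{d-1}{2}}.
\end{align}
\end{cor}

Both theorems can be tested on the same body.

\begin{exa*}[Euclidean Ball]\normalfont
For points $x_i\in\bbR^r$, the matrix $S_{ij}=\frac12|x_i-x_j|^2$ belongs to $\cS_r$ by \eqref{eq:index}, and $S(\mu)$ is the variance of $\mu$. Among the densities bounded by $M$ times the uniform density on the unit ball, none has smaller variance than the uniform density on a ball of radius $M^{-1/r}$. Taking for $\nu$ a fine discretization of the unit ball, we see that $70r$ in \eqref{eq:thm1} cannot be replaced by any number below $1$.

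Next, let $P$ satisfy \eqref{eq:approx} for the unit ball $B\subset\bbR^d$. Then $\conv(P\cup-P)\supset(1-\eps)B$, so the caps $\{u\colon\pm\ip{v}{u}\ge1-\eps\}$, with $v$ a vertex of $P$, cover the unit sphere. Each has normalized area at most $\frac12(2\eps-\eps^2)^{(d-1)/2}$. Together with Theorem~\ref{thm:main}, this yields
\begin{align}
(2-\eps)^{-\frac{d-1}{2}}\le \eps^{\frac{d-1}{2}}\,V_d(\eps)\le C\,d^6. \label{eq:twosided}
\end{align}
\end{exa*}

Equivalently, Theorem~\ref{thm:main} says that $N$ vertices always achieve the accuracy
\begin{align}
\eps\le\Big(1+O\Big(\frac{\log d}{d}\Big)\Big)N^{-\frac{2}{d-1}}. \label{eq:rate}
\end{align}
The exponent in \eqref{eq:rate} is optimal for each $d$ by \eqref{eq:twosided}. The leading constant $1$ cannot be lowered in a bound valid for all $N$, since a simplex contained in $B$ has inradius at most $1/d$.

Three limitations should be noted. First, we do not determine the exact exponential growth of $V_d(\eps)$ for fixed $\eps$; the gap is the one in \eqref{eq:twosided}. Second, \eqref{eq:NNR} and \eqref{eq:Naszodi} hold with $z$ equal to the barycenter, whereas our center is only shown to exist, unless $K$ is symmetric. Third, for symmetric bodies and distortions above about $7$, the bound of \cite{Barvinok} has the smaller exponent.

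\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:rankin}}

Passing to a principal submatrix, we assume that all $\nu_i$ are positive. We also assume $S(\nu)>0$ and $M>70r$, since otherwise $\mu=\nu$ satisfies \eqref{eq:thm1}. The first stage penalizes relative entropy.

\begin{prop}\label{prop:entropy}
For every $\ell\ge0$, there is a probability vector $\mu$ with one of the following properties:
\begin{enumerate}
\item $S(\mu)=0$ and $\mu\le\rme^{r+\ell}\nu$.
\item There is a vector $w\ge0$, whose mean $\kappa$ under $\mu$ lies in $(0,r]$, such that $\Var_\mu(w)\le r^2$ and
\begin{align}
0<\mu_i&\le\rme^{r+\ell-w_i}\,\nu_i\qquad\forall i, \label{eq:p1a}\\
S(\mu)&=(\kappa/r)^2\,\rme^{-2\ell/r}\,S(\nu). \label{eq:p1b}
\end{align}
\end{enumerate}
\end{prop}

\begin{IEEEproof}
For $\beta>0$, define
\begin{align}
G(\beta)=\min_\mu\Big\{D(\mu\|\nu)+\beta\sqrt{S(\mu)}\Big\}, \label{eq:G}
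\end{align}
where the minimum is over all probability vectors. Let $\mu$ be a minimizer and put $\kappa=\beta\sqrt{S(\mu)}$.

Suppose first that $\kappa>0$. Moving a mass $\tau$ to a coordinate where $\mu$ vanishes would change the objective by $\tau\log\tau+O(\tau)$, so all $\mu_i$ are positive. Let
\begin{align}
\lambda=\frac{\sqrt{S(\mu)}}{\beta},\qquad w_i=\frac1\lambda\sum_jS_{ij}\mu_j\ge0 .
\end{align}
The mean of $w$ under $\mu$ is $S(\mu)/\lambda=\kappa$. The first-order condition says that $\log(\mu_i/\nu_i)+w_i$ does not depend on $i$. Averaging under $\mu$ identifies its value as $G(\beta)$, so that
\begin{align}
\mu_i=\rme^{G(\beta)-w_i}\,\nu_i. \label{eq:gibbs}
\end{align}
After multiplication by $\lambda$, the second-order condition reads
\begin{align}
-S(g)+\frac{\lambda^2}{S(\mu)}\Big(\sum_iw_ig_i\Big)^2\le\lambda\sum_i\frac{g_i^2}{\mu_i}\qquad\forall g\in\cH.
\end{align}
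We apply both parts of Lemma~\ref{lem:trace} in Appendix~\ref{app:trace} and divide by $\lambda$ to obtain
\begin{align}
\kappa\le r,\qquad \kappa+\frac{\Var_\mu(w)}{\kappa}\le r+1. \label{eq:kappa}
\end{align}
In particular, $\Var_\mu(w)\le\kappa(r+1-\kappa)\le(r+1)^2/4\le r^2$.

The bound $\kappa\le r$ also holds when $\kappa=0$. Hence, evaluating the objective for $\beta'\ge\beta$ at the minimizer for $\beta$,
\begin{align}
G(\beta')\le G(\beta)+r\,\frac{\beta'-\beta}{\beta}. \label{eq:step}
\end{align}
Let $\beta_0=r/\sqrt{S(\nu)}$, and fix from now on $\beta=\beta_0\rme^{\ell/r}$. Then
\begin{align}
G(\beta)&\le G(\beta_0)+r\log\frac{\beta}{\beta_0} \label{eq:G1}\\
&\le r+\ell, \label{eq:G2}
\end{align}
where \eqref{eq:G1} is obtained by summing \eqref{eq:step} over finer and finer partitions of $[\beta_0,\beta]$, and \eqref{eq:G2} by taking $\mu=\nu$ in the definition of $G(\beta_0)$.

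If $\kappa>0$ for this $\beta$, then \eqref{eq:p1a} follows from \eqref{eq:gibbs} and \eqref{eq:G2}, while \eqref{eq:p1b} is the identity $S(\mu)=\kappa^2/\beta^2$. If $\kappa=0$, then $S$ vanishes on $J\times J$, where $J$ is the support of $\mu$. Since $\log(1/\nu(J))\le D(\mu\|\nu)=G(\beta)$, the conditional distribution $\nu(\cdot\,|J)$ has the first property.
\end{IEEEproof}

Proposition~\ref{prop:entropy} alone loses a factor $\rme^r$ in \eqref{eq:p1a}, which the second stage recovers. Let $\cP_M$ be the set of probability vectors $\mu\le M\nu$, and define on it
\begin{align}
H(\mu)=\sum_iM\nu_i\,I\Big(\frac{\mu_i}{M\nu_i}\Big).
\end{align}

\begin{prop}\label{prop:cap}
For every $\mu^0\in\cP_M$,
\begin{align}
\min_{\mu\in\cP_M}S(\mu)\le\exp\Big(\frac{4-H(\mu^0)^2}{r}\Big)\,S(\mu^0). \label{eq:p2}
\end{align}
\end{prop}

\begin{IEEEproof}
We may assume that $S$ is positive on $\cP_M$. Fix $c\in(0,1)$, and let $\mu$ minimize
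\begin{align}
L(\mu)=r\log S(\mu)-c\,H(\mu)^2
\end{align}
over the compact set $\cP_M$. We claim that $H(\mu)<2$.

Suppose instead that $H:=H(\mu)\ge2$. With $t_i=\mu_i/(M\nu_i)$, define the probability vector
\begin{align}
p_i=M\nu_i\,\frac{I(t_i)}{H},
\end{align}
whose support is $J=\{i\colon0<t_i<1\}$. If $g\in\cH$ is supported on $J$, then $\mu+\tau g\in\cP_M$ for small $|\tau|$. By \eqref{eq:ODE},
\begin{align}
\frac{\mathrm d^2}{\mathrm d\tau^2}H(\mu+\tau g)\Big|_{\tau=0}=-\sum_{i\in J}\frac{g_i^2}{M\nu_iI(t_i)}=-\frac1H\sum_{i\in J}\frac{g_i^2}{p_i}.
\end{align}
Consequently,
\begin{align}
0&\le\frac{\mathrm d^2}{\mathrm d\tau^2}L(\mu+\tau g)\Big|_{\tau=0} \label{eq:L1}\\
&\le\frac{2r\,S(g)}{S(\mu)}+2c\sum_{i\in J}\frac{g_i^2}{p_i}, \label{eq:L2}
\end{align}
where \eqref{eq:L1} holds by minimality, and in \eqref{eq:L2} we have dropped the squares of the first derivatives of $S$ and $H$, both of which have negative coefficients. Lemma~\ref{lem:trace} in Appendix~\ref{app:trace}, with $\lambda=cS(\mu)/r$, now gives
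\begin{align}
S(p)\le c\,S(\mu)<S(\mu). \label{eq:Sp}
\end{align}
On the other hand, $I/H\le\frac15$ implies $p\in\cP_M$. Moreover, Lemma~\ref{lem:flatten} in Appendix~\ref{app:gauss} provides a constant $a$ such that
\begin{align}
H(p)-H(\mu)&=\sum_iM\nu_i\Big[I\Big(\frac{I(t_i)}{H}\Big)-I(t_i)\Big]\\
&\ge a\sum_i(p_i-\mu_i)=0. \label{eq:Hp}
\end{align}
By \eqref{eq:Sp} and \eqref{eq:Hp}, $L(p)<L(\mu)$. This contradiction proves the claim.

The claim and $L(\mu)\le L(\mu^0)$ give $r\log S(\mu)\le r\log S(\mu^0)+4-cH(\mu^0)^2$. Letting $c\to1$ yields \eqref{eq:p2}.
\end{IEEEproof}

To combine the two stages, put $b=4r^2$ and $R=\min_{\mu\in\cP_M}S(\mu)/S(\nu)$. We must show that $R^r\le4900\,r^2/M^2$.

If $\log M<r+b$, we apply Proposition~\ref{prop:cap} with $\mu^0=\nu$, for which $H(\nu)=\rho(1/M)$. Since $1\le\log M\le5r^2$, the bound \eqref{eq:rho1} in Appendix~\ref{app:gauss} gives
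\begin{align}
R^r\le\frac{4\pi\rme^4\log M}{M^2}\le\frac{20\pi\rme^4\,r^2}{M^2}\le\frac{4900\,r^2}{M^2}.
\end{align}

If $\log M\ge r+b$, let $\mu^0$ be given by Proposition~\ref{prop:entropy} with $\ell=\log M-r-b$. In the first case of that proposition, $R=0$. In the second, $\mu_i^0/(M\nu_i)\le\rme^{-b-w_i}$, so $\mu^0\in\cP_M$ and, because $\rho$ is decreasing,
\begin{align}
H(\mu^0)\ge\sum_i\mu^0_i\,\rho(\rme^{-b-w_i}). \label{eq:H0}
\end{align}
Therefore,
\begin{align}
R^r&\le\exp\Big(2r\log\frac\kappa r-2\ell+4-H(\mu^0)^2\Big) \label{eq:f1}\\
&\le16\pi r^2\exp\Big(2(\kappa-r)-2\ell+\frac92-2b-2\kappa\Big) \label{eq:f2}\\
&=\frac{16\pi\rme^{9/2}\,r^2}{M^2}\le\frac{4900\,r^2}{M^2},
\end{align}
where \eqref{eq:f1} combines \eqref{eq:p1b} with \eqref{eq:p2}, and \eqref{eq:f2} uses $\log x\le x-1$, \eqref{eq:H0}, and \eqref{eq:rho2} in Appendix~\ref{app:gauss}. \hfill\IEEEQED

\subsection{Proof of Theorem~\ref{thm:main} for Vertices}\label{sec:vertices}

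Throughout the proof, let
\begin{align}
\delta(\eps)=\frac{\eps^{\frac{d-1}{2}}}{5\cdot10^4\,d^{7/2}}.
\end{align}
We first show that, under a centered prior, some point lies in many caps at once.

\begin{prop}\label{prop:heavy}
Let $X_1,\dots,X_n,Y_1,\dots,Y_n\in\bbR^d$ satisfy $\ip{X_i}{Y_j}\le1$ for all $i,j$, with equality when $i=j$. Let $\nu$ be a probability vector such that $\sum_i\nu_iX_i=0$ or $\sum_j\nu_jY_j=0$. Then, for every $\eps\in(0,1)$, there is $X\in\conv\{X_1,\dots,X_n\}$ such that
\begin{align}
\nu\{j\colon\ip{X}{Y_j}\ge1-\eps\}\ge\delta(\eps). \label{eq:heavy}
\end{align}
\end{prop}

\begin{IEEEproof}
Let $A_{ij}=1-\ip{X_i}{Y_j}$ and $S=\frac12(A+A^T)$. By \eqref{eq:index}, $S\in\cS_d$, and by the centering assumption, $S(\nu)=1$. For any probability vector $\mu$, the point $X_\mu=\sum_i\mu_iX_i$ satisfies
\begin{align}
S(\mu)=\sum_j\mu_j\big(1-\ip{X_\mu}{Y_j}\big), \label{eq:slack}
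\end{align}
and every term on the right is nonnegative. Put $\eps'=\eps d/(d+1)$. By Markov's inequality, it suffices to find $M$ and a probability vector $\mu\le M\nu$ with
\begin{align}
S(\mu)\le\eps',\qquad (d+1)M\le1/\delta(\eps). \label{eq:goal}
\end{align}
Indeed, for $X=X_\mu$, the set in \eqref{eq:heavy} then has $\mu$-mass at least $1/(d+1)$.

If $\eps\ge1/d$, Theorem~\ref{thm:rankin} gives \eqref{eq:goal} with $M=70d\,(\eps')^{-d/2}$, since
\begin{align}
(d+1)M\le70\sqrt{\rme}\;d^{3/2}(d+1)\,\eps^{-\frac{d-1}{2}}\le1/\delta(\eps).
\end{align}

If $\eps<1/d$, we apply Theorem~\ref{thm:rankin} twice, the second time in one dimension less. The first application gives $\mu^1\le M_1\nu$ with
\begin{align}
S(\mu^1)\le\frac1{d+1},\qquad M_1=70d\,(d+1)^{\frac d2}.
\end{align}
Let $b_j=\ip{X_{\mu^1}}{Y_j}\le1$ and $J=\{j\colon b_j>0\}$. By \eqref{eq:slack},
\begin{align}
Z:=\sum_{j\in J}\mu^1_jb_j\ge1-S(\mu^1)\ge\frac{d}{d+1}.
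\end{align}
For $i,j\in J$, define
\begin{align}
\nu'_j=\frac{\mu^1_jb_j}{Z},\qquad A'_{ij}=\frac{A_{ij}}{b_j},\qquad S'=\tfrac12(A'+A'^{\,T}).
\end{align}
The matrix $S'$ satisfies \eqref{eq:index} with the vectors $X_i$ and $Y_j/b_j$. The latter lie in the hyperplane $\{y\colon\ip{X_{\mu^1}}{y}=1\}$, so $S'\in\cS_{d-1}$. Furthermore,
\begin{align}
S'(\nu')=\frac1{Z^2}\sum_{i,j\in J}\mu^1_ib_i\,\mu^1_j\,A_{ij}\le\frac{S(\mu^1)}{Z^2}\le\frac{d+1}{d^2}.
\end{align}
The second application of Theorem~\ref{thm:rankin} thus gives $\mu\le M_2\nu'$, supported on $J$, with
\begin{align}
S'(\mu)\le\eps',\qquad M_2=70(d-1)\Big(\frac{(d+1)^2}{d^3\eps}\Big)^{\frac{d-1}{2}}\ge1.
\end{align}
Since $A_{ij}\le A'_{ij}$, we have $S(\mu)\le\eps'$. Finally, $\mu\le M\nu$ with $M=M_1M_2/Z$, and
\begin{align}
(d+1)M&\le4900\,(d-1)(d+1)^{\frac52}\Big(1+\frac1d\Big)^{\frac{3(d-1)}{2}}\eps^{-\frac{d-1}{2}}\\
&\le4900\,\Big(\frac{3\rme}{2}\Big)^{\frac32}d^{\frac72}\,\eps^{-\frac{d-1}{2}}\le1/\delta(\eps),
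\end{align}
which establishes \eqref{eq:goal}.
\end{IEEEproof}

Next, we replace the point, which depends on the prior, by one measure that serves all caps.

\begin{prop}\label{prop:measure}
For every $\eps\in(0,1)$, there are $z\in\bbR^d$ and a Borel probability measure $Q$ on $K$ such that every closed half-space meeting $(1-\eps)K+\eps z$ has $Q$-measure at least $\delta(\eps)/2$.
\end{prop}

\begin{IEEEproof}
Let $u_1,u_2,\dots$ be dense in the unit sphere, with the origin in the interior of $\conv\{u_1,\dots,u_{d+1}\}$. Choose $x_j\in K$ with $\ip{x_j}{u_j}=h_K(u_j)$. For $n\ge d+1$ and a positive probability vector $\nu\in\bbR^n$, let $z=z_n(\nu)$ maximize
\begin{align}
\sum_{j=1}^n\nu_j\log\big(h_K(u_j)-\ip{z}{u_j}\big) \label{eq:center}
\end{align}
over the interior of the polytope $K_n=\{z\colon\ip{z}{u_j}\le h_K(u_j)\ \forall j\le n\}$, which contains $K$. The function \eqref{eq:center} has a negative definite Hessian and tends to $-\infty$ at the boundary. Hence $z_n(\nu)$ is unique and, by the implicit function theorem, continuous in $\nu$. It lies in the fixed compact set $K_{d+1}$.

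The vectors
\begin{align}
X_i=x_i-z,\qquad Y_j=\frac{u_j}{h_K(u_j)-\ip{z}{u_j}}
\end{align}
satisfy the assumptions of Proposition~\ref{prop:heavy}, because $\sum_j\nu_jY_j=0$ is the first-order condition for \eqref{eq:center}. Write the resulting point as $X=x-z$ with $x\in K$. The inequality $\ip{X}{Y_j}\ge1-\eps$ is equivalent to $\Psi(x,z,u_j)\ge0$, where
\begin{align}
\Psi(x,z,u)=\ip{x-\eps z}{u}-(1-\eps)h_K(u).
\end{align}
Lemma~\ref{lem:minimax} in Appendix~\ref{app:minimax} therefore yields $z$ and $Q$ such that $Q\{x\colon\Psi(x,z,u)\ge0\}\ge\delta(\eps)/2$ for every unit vector $u$. Every closed half-space meeting $(1-\eps)K+\eps z$ contains one of these sets.
\end{IEEEproof}

It remains to pass from the measure to a finite set. Put $\eps_1=\eps-\eps/d$, and let $z$ and $Q$ be given by Proposition~\ref{prop:measure} for $\eps_1$. Take a polytope attaining $V(K,\eps/d)$, and let $P'$ be its image under $x\mapsto(1-\eps_1)x+\eps_1z$. The vertices of $P'$ lie in $(1-\eps_1)K+\eps_1z$. Since $(1-\eps_1)(1-\eps/d)\ge1-\eps$, the polytope $P'$ contains a translate of $(1-\eps)K$. Applying Lemma~\ref{lem:sample} in Appendix~\ref{app:sample} to the vertices of $P'$, we get, for every integer $k\ge1$,
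\begin{align}
V(K,\eps)&\le\frac{4k(d+1)}{\delta(\eps_1)}+2^{-k}\,V(K,\eps/d)\\
&\le5\cdot10^5\,k\,d^{\frac92}\,\eps^{-\frac{d-1}{2}}+2^{-k}\,V(K,\eps/d), \label{eq:rec}
\end{align}
where \eqref{eq:rec} uses $d+1\le\frac32d$ and $(1-1/d)^{-(d-1)/2}\le\sqrt\rme$.

Choose $k=\lceil d\log_2d\rceil+1$, so that $2^{-k}\le\frac12d^{-d}$ and $k\le2d^{3/2}$. Iterating \eqref{eq:rec} $m$ times gives
\begin{align}
V(K,\eps)\le10^6\,d^6\,\eps^{-\frac{d-1}{2}}\sum_{j<m}2^{-j}+2^{-m}d^{-dm}\,V(K,\eps/d^m). \label{eq:iter}
\end{align}
To control the last term, translate $K$ so that $r_1B\subset K\subset r_2B$ for some $r_1,r_2>0$. The convex hull of a maximal $\eps r_1$-separated subset of $K$ has support function at least $h_K-\eps r_1\ge(1-\eps)h_K$ on the unit sphere. Thus, by comparison of volumes,
\begin{align}
V(K,\eps)\le\Big(\frac{3r_2}{r_1\eps}\Big)^d\qquad\forall\eps\in(0,1). \label{eq:crude}
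\end{align}
By \eqref{eq:crude}, the last term of \eqref{eq:iter} vanishes as $m\to\infty$, which proves \eqref{eq:thm2} for $V(K,\eps)$. \hfill\IEEEQED

\subsection{Proof of Theorem~\ref{thm:main} for Facets}

Because the center is not prescribed, this case does not follow from the previous one by polarity alone. We repeat the last two steps with the roles of points and hyperplanes exchanged. Assume that the origin is interior to $K$.

\begin{prop}\label{prop:dual}
For every $\eps\in(0,1)$, there are $z\in K$ and a Borel probability measure $Q$ on $K^\circ$ with the following property. The body $K'=(K-\eps z)/(1-\eps)$ contains $K$, and every closed half-space meeting $(K')^\circ$ has $Q$-measure at least $\delta(\eps)/2$.
\end{prop}

\begin{IEEEproof}
Let $x_1,x_2,\dots$ be dense in $\partial K$, with $x_1,\dots,x_{d+1}$ affinely independent, and choose $y_j\in K^\circ$ with $\ip{x_j}{y_j}=1$. For $n\ge d+1$ and a positive probability vector $\nu\in\bbR^n$, the point $z=z_n(\nu)=\sum_j\nu_jx_j$ is interior to $K$. The vectors
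\begin{align}
X_i=x_i-z,\qquad Y_j=\frac{y_j}{1-\ip{z}{y_j}}
\end{align}
satisfy the assumptions of Proposition~\ref{prop:heavy}, which are symmetric in $X$ and $Y$. Hence some convex combination $Y=\sum_j\alpha_jY_j$ satisfies $\nu\{i\colon\ip{X_i}{Y}\ge1-\eps\}\ge\delta(\eps)$.

Let $\Lambda=\sum_j\alpha_j/(1-\ip{z}{y_j})$. Then $y=Y/\Lambda$ lies in $K^\circ$, and $1-\ip{z}{y}=1/\Lambda$. The inequality $\ip{X_i}{Y}\ge1-\eps$ is therefore equivalent to $\Psi(y,z,x_i)\ge0$, where now
\begin{align}
\Psi(y,z,x)=\ip{x-\eps z}{y}-(1-\eps).
\end{align}
Lemma~\ref{lem:minimax} in Appendix~\ref{app:minimax} yields $z\in K$ and $Q$ such that
\begin{align}
Q\{y\colon\ip{x'}{y}\ge1\}\ge\delta(\eps)/2\qquad\forall x'\in\partial K'. \label{eq:dualcap}
\end{align}
Since $z\in K$, we have $K'\supset K$, so the origin is interior to $K'$. Any closed half-space can thus be written as $\{y\colon\ip{x'}{y}\ge s\}$ with $x'\in\partial K'$. If it meets $(K')^\circ$, then $s\le1$ and \eqref{eq:dualcap} applies.
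\end{IEEEproof}

Apply Proposition~\ref{prop:dual} with $\eps_1=\eps-\eps/d$. Take an intersection of half-spaces attaining $F(K,\eps/d)$, and let $P'$ be its image under $x\mapsto(x-\eps_1z)/(1-\eps_1)$. Then $P'$ contains $K'$ and lies in a translate of $(1-\eps)^{-1}K$. In particular, $P'=U^\circ$ for a set $U\subset(K')^\circ$ of $F(K,\eps/d)$ points.

Lemma~\ref{lem:sample} in Appendix~\ref{app:sample} gives a finite set $W\subset K^\circ$ with $U\subset\conv W$, so that $K\subset W^\circ\subset P'$. Its bound on $|W|$ shows that \eqref{eq:rec} holds with $F$ in place of $V$. So does \eqref{eq:crude}, by applying the same net argument to $K^\circ$ and taking polars. The iteration \eqref{eq:iter} completes the proof. \hfill\IEEEQED

\subsection{Proofs of Corollaries~\ref{cor:matrix} and~\ref{cor:sym}}

In Corollary~\ref{cor:matrix}, the first assumption reduces to the second upon replacing $A$ by $\left(\begin{smallmatrix}A&-A\\-A&A\end{smallmatrix}\right)$, which has the same rank. Under the second assumption, the matrix $S_{ij}=1-\frac12(A_{ij}+A_{ji})$ belongs to $\cS_r$ by \eqref{eq:index}, and $S(\nu)\le1$ for the uniform $\nu$. We may assume $n\ge r+1$. Theorem~\ref{thm:rankin} with $M=n/(r+1)$ gives a probability vector $\mu$ with $\mu_i\le1/(r+1)$ and
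\begin{align}
\frac{\eps\,r}{r+1}\le\eps\Big(1-\sum_i\mu_i^2\Big)\le S(\mu)\le\Big(\frac{70\,r(r+1)}{n}\Big)^{\frac2r}.
\end{align}
The result follows because $70(1+1/r)^{r/2}\le70\sqrt\rme\le120$.

For Corollary~\ref{cor:sym}, note that if $K=-K$ and $P$ satisfies \eqref{eq:approx}, then
\begin{align}
(1-\eps)K\subset\tfrac12P+\tfrac12(-P)\subset\conv(P\cup-P)\subset K.
\end{align}
Taking for $K$ the unit ball of the dual space and $\eps=1-1/\tau$, the vertices $v$ of $P$ satisfy $\|x\|/\tau\le\max_v|\ip{x}{v}|\le\|x\|$ for all $x$. \hfill\IEEEQED

\appendices

\section{A Trace Bound}\label{app:trace}

\begin{lem}\label{lem:trace}
Let $S\in\cS_r$, let $p$ be a probability vector with support $J$, and let $a\in\bbR^n$ and $\lambda\ge0$. Suppose that every $g\in\cH$ supported on $J$ satisfies
\begin{align}
-S(g)+\Big(\sum_ia_ig_i\Big)^2\le\lambda\sum_{i\in J}\frac{g_i^2}{p_i}. \label{eq:tracehyp}
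\end{align}
Then $S(p)\le r\lambda$ and $S(p)+\Var_p(a)\le(r+1)\lambda$.
\end{lem}

\begin{IEEEproof}
Equip the space $E$ of such $g$ with the inner product $(g,g')=\sum_{i\in J}g_ig_i'/p_i$. For $i\in J$, let $v_i=e_i-p\in E$, where $e_i$ is the $i$th coordinate vector. Since $(g,v_i)=g_i/p_i$, we have $\sum_{i\in J}p_i(g,v_i)^2=(g,g)$. Hence the trace of any quadratic form $q$ on $E$ equals $\sum_{i\in J}p_i\,q(v_i)$.

Because $S_{ii}=0$, the form $-S$ has trace
\begin{align}
-\sum_{i\in J}p_i\Big(S_{ii}-2\sum_jS_{ij}p_j+S(p)\Big)=S(p).
\end{align}
It has at most $r$ positive eigenvalues, each at most $\lambda$ by \eqref{eq:tracehyp}, which gives the first inequality. Adding the rank-one form $(\sum_ia_ig_i)^2$ raises the trace by $\Var_p(a)$ and the number of positive eigenvalues by at most one, which gives the second.
\end{IEEEproof}

\section{Bounds on the Gaussian Isoperimetric Function}\label{app:gauss}

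\begin{lem}\label{lem:rho}
For every $u\ge1$,
\begin{align}
\rho(\rme^{-u})^2\ge2u-\log(4\pi u). \label{eq:rho1}
\end{align}
Moreover, let $r\ge1$ and $b=4r^2$, and let $w\ge0$ be a random variable with mean $\kappa\le r$ and variance at most $r^2$. Then
\begin{align}
\big(\bbE[\rho(\rme^{-b-w})]\big)^2\ge2b+2\kappa-\log(16\pi r^2)-\tfrac12. \label{eq:rho2}
\end{align}
\end{lem}

\begin{IEEEproof}
Write $\rme^{-u}=1-\Phi(x)$ with $x>0$, and abbreviate $\rho=\rho(\rme^{-u})=\rme^u\varphi(x)$. The tail bound $1-\Phi(x)\le\varphi(x)/x$ says that $x\le\rho$. Hence
\begin{align}
2u=x^2+\log(2\pi\rho^2)\le\rho^2+\log(2\pi\rho^2).
\end{align}
This gives \eqref{eq:rho1} when $\rho^2\le2u$, and otherwise \eqref{eq:rho1} is immediate.

By \eqref{eq:rho1} and $\log(b+w)\le\log b+w/b$,
\begin{align}
\rho(\rme^{-b-w})^2\ge\xi:=2b-\log(4\pi b)+\Big(2-\frac1b\Big)w.
\end{align}
Since $b\ge4$, we have $\log(4\pi b)\le b$, so $\xi\ge b$. The square root is $\frac{1}{2\sqrt b}$-Lipschitz on $[b,\infty)$, and $\Var(\xi)\le4r^2=b$. Therefore,
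\begin{align}
\big(\bbE[\sqrt\xi\,]\big)^2=\bbE[\xi]-\Var(\sqrt\xi\,)\ge\bbE[\xi]-\tfrac14 .
\end{align}
Together with $\kappa/b\le\frac14$, this yields \eqref{eq:rho2}.
\end{IEEEproof}

\begin{lem}\label{lem:flatten}
For every $H\ge2$, there is a constant $a$ such that, for all $t\in[0,1]$,
\begin{align}
I\Big(\frac{I(t)}{H}\Big)-I(t)\ge a\Big(\frac{I(t)}{H}-t\Big).
\end{align}
\end{lem}

\begin{IEEEproof}
Let $t_*$ solve $\rho(t_*)=H$, and put $a=I'(t_*)$. Since $\rho(1-\Phi(1))=1.52\ldots<2$, we have $t_*<1-\Phi(1)<\frac12$, and so $a>1$ by \eqref{eq:ODE}. The concave function $\psi(t)=I(t)-at$ vanishes at $0$, increases on $[0,t_*]$ and decreases on $[t_*,1]$. With $t'=I(t)/H$, we must show that $\psi(t')\ge\psi(t)$. Note that $t'=t_*$ when $t=t_*$ or $t=1-t_*$.

If $t\le t_*$, then $t\le t'\le t_*$, because $\rho$ is decreasing and $I$ increases on $[0,\frac12]$. If $t_*\le t\le1-t_*$, then $I(t)\ge I(t_*)$ and $\rho(t)\le H$, so $t_*\le t'\le t$. In both cases $\psi(t')\ge\psi(t)$. Finally, if $t>1-t_*$, then $t'\le t_*$, so $\psi(t')\ge0$, whereas $\psi(t)\le\frac25-\frac12<0$.
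\end{IEEEproof}

\section{A Minimax Lemma with a Moving Center}\label{app:minimax}

We use Kakutani's theorem \cite{Kakutani}: a correspondence from a nonempty compact convex subset of a Euclidean space to itself, with closed graph and nonempty convex values, has a fixed point. The argument follows the pattern of the market equilibrium lemma in \cite{Debreu}.

\begin{lem}\label{lem:minimax}
Let $\Omega$, $\mathcal Z$ and $T$ be compact metric spaces, let $\Psi\colon\Omega\times\mathcal Z\times T\to\bbR$ be continuous, let $t_1,t_2,\dots$ be dense in $T$, and let $\delta\in(0,1)$. Suppose that, for every large $n$, there is a continuous map $z_n$ from the positive probability vectors in $\bbR^n$ to $\mathcal Z$ such that, for each such $\nu$, some $\omega\in\Omega$ satisfies
\begin{align}
\nu\{j\le n\colon\Psi(\omega,z_n(\nu),t_j)\ge0\}\ge\delta. \label{eq:minhyp}
\end{align}
Then there are $z\in\mathcal Z$ and a Borel probability measure $Q$ on $\Omega$ such that
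\begin{align}
Q\{\omega\colon\Psi(\omega,z,t)\ge0\}\ge\delta/2\qquad\forall t\in T.
\end{align}
\end{lem}

\begin{IEEEproof}
Fix a large $n$. For any probability vector $\nu\in\bbR^n$, let $\tilde\nu_j=(1-\frac\delta2)\nu_j+\frac{\delta}{2n}$. Call a set $A\subset\{1,\dots,n\}$ \emph{admissible} for $\nu$ if some $\omega\in\Omega$ satisfies $\Psi(\omega,z_n(\tilde\nu),t_j)\ge0$ for all $j\in A$. Let $\Gamma(\nu)\subset[0,1]^n$ be the convex hull of the indicator vectors of the admissible sets.

By continuity and compactness, each $A$ is admissible for a closed set of $\nu$. As there are finitely many $A$, the graph of $\Gamma$ is closed. By \eqref{eq:minhyp}, some admissible set has $\tilde\nu(A)\ge\delta$, and hence $\nu(A)\ge\delta/2$. Kakutani's theorem therefore applies to the correspondence
\begin{align}
(\nu,g)\mapsto\operatorname*{arg\,min}_{\nu'}\ip{\nu'}{g}\ \times\ \{g'\in\Gamma(\nu)\colon\ip{\nu}{g'}\ge\delta/2\}
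\end{align}
on the product of the probability simplex and $[0,1]^n$. At a fixed point, $g\in\Gamma(\nu)$ and $\min_jg_j=\ip{\nu}{g}\ge\delta/2$. Write $g$ as a mixture of indicators of admissible sets, and let $Q_n$ be the same mixture of point masses at the corresponding points $\omega$. With $\zeta_n=z_n(\tilde\nu)$, we obtain
\begin{align}
Q_n\{\omega\colon\Psi(\omega,\zeta_n,t_j)\ge0\}\ge\delta/2\qquad\forall j\le n. \label{eq:Qn}
\end{align}

Along a subsequence, $\zeta_n\to z$ and $Q_n\to Q$ weakly. Fix $t\in T$ and $\eta>0$. By uniform continuity, if $t_j$ is close enough to $t$ and $n$ is large in the subsequence, then the set in \eqref{eq:Qn} lies in the closed set $\{\omega\colon\Psi(\omega,z,t)\ge-\eta\}$. By the portmanteau theorem, this closed set has $Q$-measure at least $\delta/2$. Letting $\eta\to0$ completes the proof.
\end{IEEEproof}

\section{Capturing Deep Points by Random Sampling}\label{app:sample}

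For a single point, an estimate of the following type is due to Hayakawa, Lyons and Oberhauser \cite{HLO}. We include a short proof based on the sampling argument of G\"artner and Welzl \cite{GW}. Adding the missed points afterwards is Rogers' device, also used in \cite{NNR}.

\begin{lem}\label{lem:sample}
Let $Q$ be a Borel probability measure on a convex body $L\subset\bbR^d$, and let $\eta\in(0,1)$. Let $U$ be a finite set such that every closed half-space meeting $U$ has $Q$-measure at least $\eta$. Then, for every integer $k\ge1$, there is $W\subset L$ with $U\subset\conv W$ and
\begin{align}
|W|\le\frac{2k(d+1)}{\eta}+2^{-k}|U|.
\end{align}
\end{lem}

\begin{IEEEproof}
Fix $x\in U$, let $m=\lceil2(d+1)/\eta\rceil-1$, and draw $\xi_1,\dots,\xi_{m+1}$ independently from $Q$. Call an index \emph{essential} if deleting its point increases the distance from $x$ to the convex hull of the sample. By Carath\'eodory's theorem, at most $d+1$ indices are essential. By symmetry, the index $m+1$ is then essential with probability at most $(d+1)/(m+1)\le\eta/2$.

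Suppose that $x\notin\conv\{\xi_1,\dots,\xi_m\}$, and let $q$ be the point of this hull nearest to $x$. With conditional probability at least $\eta$, we have $\ip{\xi_{m+1}-x}{x-q}\ge0$. In that event $\ip{\xi_{m+1}-q}{x-q}>0$, so moving from $q$ towards $\xi_{m+1}$ decreases the distance to $x$, and $m+1$ is essential. Consequently,
\begin{align}
\bbP\big[x\notin\conv\{\xi_1,\dots,\xi_m\}\big]\le\tfrac12.
\end{align}

It follows that the convex hull of $km$ independent points misses each $x\in U$ with probability at most $2^{-k}$. Some realization thus misses at most $2^{-k}|U|$ points of $U$. Those points belong to $L$, since a point outside $L$ lies in a closed half-space disjoint from $L$. Adding them to the sample gives $W$.
\end{IEEEproof}

\end{document}
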